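# Complete duality for martingale optimal transport in continuous time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that martingale optimal transport in continuous time has no duality gap and that its dual problem is attained. This holds for every nonnegative Borel payoff of the path, for any finite number of marginals, and for both continuous and càdlàg paths. Payoffs with exercise rights are included. On the line the marginals are arbitrary. In higher dimension they satisfy a nondegeneracy condition, and we show that some condition is necessary. The optimal hedge works path by path, and it is also given by a single integrand valid under all calibrated models. For càdlàg paths this last assertion uses a medial limit. Everything else is proved in ZFC.

## 1. Introduction

Let $\mathcal M$ be the set of martingale laws with marginals $\mu_0,\dots,\mu_n$ at dates $0=t_0<\dots<t_n=T$. The basic question of model-free pricing is whether

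$$
\sup_{P\in\mathcal M}E_P[F]=\min\Big\{\sum_i\mu_i(\varphi_i):\ \sum_i\varphi_i(X_{t_i})+\int_0^TH\,dX\ge F\Big\} \tag{1}
$$

for every measurable $F\ge0$, with the minimum attained. Such a statement is called *complete duality*.

**Previous results.** Kellerer [Ke] proved complete duality for classical transport. For martingales on the line in discrete time it is due to Beiglböck, Nutz and Touzi [BNT] and to Nutz, Stebegg and Tan [NST]. De March [De] treats one step in $\mathbb R^d$, under an assumption implied by the continuum hypothesis and with potentials that need not be measurable.

In continuous time the known results are partial.

- There is no gap for uniformly continuous payoffs [DS1, DS2, HO].
- Guo, Tan and Touzi [GTT] treat a class of upper semicontinuous payoffs, with a supermartingale in place of the integral. They leave open whether it can be replaced by a single stochastic integral.
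- Cheridito, Kiiski, Prömel and Soner [CKPS] treat Borel payoffs. Their dual set is an abstract Fatou closure, whose elements are not shown to split into an option position and a trading gain.
- Herrmann and Stebegg [HS] prove attainment for two marginals on the line and payoffs $f(\int X\,dA)$.
- Beiglböck, Nutz and Stebegg [BNS] prove complete duality for Skorokhod embedding, which corresponds to payoffs invariant under time change. They note that a duality theory with dual existence "has been elusive" for continuous-time martingale transport.
- Without marginal constraints, a single optimal integrand is known for continuous paths [NN], for jumps dominated by a diffusion [N2], and for general jumps under continuity assumptions [BT].

**What is new.** Theorem 1 proves (1) with no regularity or structural assumption on $F$. Proposition 9 shows that for unrestricted marginals in $\mathbb R^5$ a measurable optimizer need not exist.

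We follow the capacitability scheme of [Ke, BNT], with a localization in the spirit of [BNS]. Two obstacles are particular to continuous time. First, $\mathcal M$ is not compact. In Section 4 we compactify it and show that the added models can be repaired with arbitrarily small loss of payoff. Second, a limit of stochastic integrals has no evident model-independent integrand. In Section 6 we carry through all limits the property that the portfolio would survive any jump, including jumps that the model forbids. This bounds the integrands pointwise and allows us to average them.

## 2. Setting and main theorem

### Models

The laws $\mu_i$ on $\mathbb R^d$ have finite first moments and increase in convex order. Fix $q\ge0$. Let $\mathbf D$ be the space of càdlàg paths

$$\omega=(X,A):[0,T]\to\mathbb R^d\times[0,1]^q$$

with $A$ nondecreasing in each coordinate. Let $\mathbf C$ be the subset of continuous paths. Throughout, $\Omega$ is either $\mathbf C$ or $\mathbf D$, with its raw canonical filtration $\mathbb F$.

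The set $\mathcal M$ consists of the laws on $\Omega$ under which $X$ is an $\mathbb F$-martingale with $X_{t_i}\sim\mu_i$ for all $i$. Put

$$v(F)=\sup_{P\in\mathcal M}E_P[F].$$

The process $A$ is observed but not traded, and $q=0$ is the classical case. With $q=1$ it can be an averaging process as in [HS]. It can also encode an exercise time $\tau$, as $1_{[\tau,T]}$ on $\mathbf D$ or as $(t-\tau)^+/T$ on $\mathbf C$. This gives American options in the weak formulation of [HN].

### Components

Period $i$ is the interval $[t_{i-1},t_i]$. A *coupling* of this period is a martingale coupling $\pi=\mu_{i-1}(dx)\pi_x(dy)$ of $\mu_{i-1}$ and $\mu_i$.

For $d=1$ we make no assumption. Write $u_\mu(x)=\int|x-y|\,\mu(dy)$. The *components* of period $i$ are the connected components $I$ of $\{u_{\mu_{i-1}}<u_{\mu_i}\}$. By the Beiglböck–Juillet decomposition [BJ], [BNT, Proposition 2.3], every coupling fixes the points outside the components. It sends $\mu_I:=\mu_{i-1}|_I$ to a measure $\nu_I$ on $\bar I$ that does not depend on the coupling, and $u_{\mu_I}<u_{\nu_I}$ on $I$. Let $J$ be $I$ together with those endpoints that are atoms of $\nu_I$.

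For $d\ge2$ we assume the following.

> **(N)** For each $i$ there are an open convex set $I$ with $\mu_i(I)=1$ and a coupling $\pi$ such that the convex hull of $\operatorname{supp}\pi_x$ contains $I$ for $\mu_{i-1}$-a.e. $x$.

Then $I$ is the only component of period $i$, and $J:=I$. Condition (N) holds for the marginals of any martingale with positive transition densities on an open convex state space.

Set $J_i(x)=J$ if $x$ lies in the component $I$ of period $i$, and $J_i(x)=\{x\}$ if $x$ lies in no component. Let $\Omega^*$ be the Borel set of paths such that, for every $i$, the closure of $\{X_t:t_{i-1}\le t\le t_i\}$ lies in $J_i(X_{t_{i-1}})$. If every period has the component $\mathbb R^d$, then $\Omega^*=\Omega$.

Every $P\in\mathcal M$ is carried by $\Omega^*$. Moreover, once $X$ or $X_-$ reaches an endpoint of the component, $X$ stays there until the period ends. Both facts hold because a nonnegative supermartingale is absorbed when it or its left limit vanishes. Apply this to $\operatorname{dist}(X,I^c)$, and for $d=1$ to the distance from each finite endpoint.

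### Static portfolios

A *spread* of period $i$ is a Borel function $\chi:\mathbb R^d\to\mathbb R$ that is convex on each set $J$ of that period. It pays $\chi(X_{t_i})-\chi(X_{t_{i-1}})$ and costs

$$p_i(\chi)=\sup_\pi\int\big(\pi_x(\chi)-\chi(x)\big)\,\mu_{i-1}(dx)\in[0,\infty].$$

For integrable $\chi$ this is $\mu_i(\chi)-\mu_{i-1}(\chi)$. For $d=1$ the integral does not depend on $\pi$ and is the generalized integral of [BNT, HS]. Indeed, by [BNT, Lemma 4.1], the component $I$ contributes

$$\frac12\int_I(u_{\nu_I}-u_{\mu_I})\,d\chi''+\int_{J\setminus I}|\Delta\chi|\,d\nu_I, \tag{2}$$

where $\Delta\chi$ is the jump of $\chi$ at an endpoint.

A *static portfolio* $S$ consists of spreads $\chi_1,\dots,\chi_n$ and Borel functions $g_0,\dots,g_n:\mathbb R^d\to[0,\infty]$ with finite price

$$p(S)=\sum_i\mu_i(g_i)+\sum_ip_i(\chi_i).$$

Its intrinsic value at time $t$ is

$$S_t=\sum_{t_i\le t}g_i(X_{t_i})+\sum_i\big(\chi_i(X_{t\wedge t_i})-\chi_i(X_{t\wedge t_{i-1}})\big).$$

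Thus $S_T=\sum_i\varphi_i(X_{t_i})$, where $\varphi_i=g_i+\chi_i-\chi_{i+1}$ and $\chi_0=\chi_{n+1}=0$. When the spreads are integrable, $p(S)=\sum_i\mu_i(\varphi_i)$. The generalized price, the restriction to components and a lower bound on $F$ are all needed already for one step on the line [BNT, Section 8].

### Trading

Under $P\in\mathcal M$ we use the usual augmentation of $\mathbb F$ and the finite measure

$$\mathfrak m_P(B)=E_P\Big[(1+\operatorname{tr}[X]_T)^{-1}\int_{(0,T]}1_B\,d\operatorname{tr}[X]\Big].$$

Since $X$ is a martingale, predictable processes that agree $\mathfrak m_P$-a.e. have the same integral. An *integrand* is a process $H$ that agrees $\mathfrak m_P$-a.e. with a predictable $X$-integrable process. It is *$(S,P)$-admissible* if $S+H\cdot X\ge0$ on $[0,T]$, $P$-a.s.

We also use a pathwise notion, modelled on [V, CKPS]. A strategy is *simple* if it is predictable and changes only at finitely many $\mathbb F$-stopping times. A *simple hedge* is a pair $(S,W)$ with $W=S+H\cdot X\ge0$ on $[0,T]\times\Omega^*$ for a simple $H$.

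The *pathwise hedges* form the smallest class that contains the simple hedges and is closed under finite convex combinations and the following limit operation.

> Let $(S^m,W^m)$ be in the class, with $\sup_mp(S^m)<\infty$. Let $S$ be a static portfolio such that $\chi_i^m\to\chi_i$ everywhere and $g_i^m\to g_i$ on $\{g_i<\infty\}$. Then $(S,\liminf_mW^m)$ is in the class.

Where $S$ is finite, the trading gain $G=W-S$ is thus built path by path from the gains of simple strategies.

Finally, a *mean* is a positive linear functional $\Lambda$ on $\ell^\infty$ that extends the limit. A *medial limit* is a mean that is universally measurable on $[0,1]^{\mathbb N}$ and commutes with integration of uniformly bounded sequences against finite measures. Medial limits exist under the continuum hypothesis [Me] and under Martin's axiom [No]. Nutz [N1] used them to aggregate stochastic integrals.

### Main result

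**Theorem 1.** *Let $d=1$, or assume (N). Let $F:\Omega\to[0,\infty]$ be Borel, or merely upper semianalytic. If $v(F)<\infty$, there is a static portfolio $S$ with $p(S)=v(F)$ and the following properties.*

**(a)** *There is a pathwise hedge $(S,W)$ with $W_T\ge F$ on every path in $\Omega^*$.*

**(b)** *For every $P\in\mathcal M$ there is an $(S,P)$-admissible $H$ with*

$$\sum_{i=0}^n\varphi_i(X_{t_i})+\int_0^TH\,dX\ge F\qquad P\text{-a.s.}$$

**(c)** *If $\Omega=\mathbf C$, a single $\mathbb F$-predictable $H$ satisfies (b) for all $P\in\mathcal M$. If $\Omega=\mathbf D$ and a medial limit exists, the same holds with $H$ measurable for the universal completion of the predictable $\sigma$-field.*

*Conversely, whether or not $v(F)$ is finite, every static portfolio satisfying (a) or (b) has $p(S)\ge v(F)$.*

We do not know whether the medial limit can be removed from (c).

**Corollary 2.** *An analytic set $B\subset\Omega^*$ is null under all $P\in\mathcal M$ if and only if some pathwise hedge of price zero has $W_T=\infty$ on $B$. If $P$ attains $v(F)<\infty$, the hedge in (b) replicates $F$ exactly, $P$-a.s.*

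The first statement is the case $F=\infty\cdot1_B$. The second follows from Lemma 3 below.

## 3. Static portfolios

**Lemma 3.** *If $H$ is $(S,P)$-admissible and $V=S+H\cdot X$, then $E_P[V_T]\le p(S)$ and $P(\sup_tV_t>a)\le p(S)/a$ for $a>0$.*

*Proof.* Choose a Borel subgradient $\nabla\chi_i$ on the components, and set it to zero elsewhere. Let $\delta_t=\nabla\chi_i(X_{t_{i-1}})$ on $(t_{i-1},t_i]$, and put $\tilde S=S-\delta\cdot X$. In $\tilde S$ each spread is replaced by

$$B_x(y)=\chi_i(y)-\chi_i(x)-\nabla\chi_i(x)\cdot(y-x),\qquad x=X_{t_{i-1}}. \tag{3}$$

This function is nonnegative and convex on $J_i(x)$. By absorption at endpoints, $\tilde S$ is a.s. càdlàg. Jensen's inequality gives

$$\tilde S_t\le N_t:=E_P[\tilde S_T\mid\mathcal F_t],\qquad E_P[N_T]\le p(S). \tag{4}$$

Hence $N+(H+\delta)\cdot X\ge V\ge0$. A stochastic integral of a local martingale that is bounded below is a local martingale [AS]. Applied to $(X,N)$, this shows that $N+(H+\delta)\cdot X$ is a nonnegative supermartingale with initial mean at most $p(S)$. Both claims follow. ∎

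For each component fix $d+1$ affinely independent points of $J$, including all points of $J\setminus I$. A spread is *normalized* if it vanishes at these points and outside the components. A hedge is normalized if its spreads are.

Every simple hedge can be normalized. On each $I$, subtract from $\chi_i$ the affine function that interpolates it at the chosen points, and set $\chi_i=0$ elsewhere. When $X_{t_{i-1}}\in I$, add the slope of that affine function to $H$ during period $i$. This changes neither the price nor $W$.

**Lemma 4.** *Let $(S^m,W^m)$ be normalized pathwise hedges with $\limsup_mp(S^m)\le c<\infty$. There is a normalized pathwise hedge with $p(S)\le c$ and $W\ge\liminf_mW^m$.*

*Proof.* We first show that for compact $K\subset J$ and every normalized spread $\chi$,

$$\sup_K|\chi|\le C_K\,p_i(\chi). \tag{5}$$

Enlarge $K$ to contain the normalization points. It suffices to bound $\inf_a\sup_K|\chi-a|$ over affine $a$, because $a$ is controlled by its values at those points.

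Let $d=1$. By (2), the $\chi''$-mass of a compact subset of $I$ is $O(p_i(\chi))$. Subtract a tangent at a fixed point of $I$. Then $\chi\ge0$ on $J$, and $\chi$ and its slopes are $O(p_i(\chi))$ on compact subsets of $I$. For an endpoint $b\in J$, fix a coupling $\pi$ and a compact $K'\subset I$ with $\pi(K'\times\{b\})>0$. With $B_x$ as in (3),

$$p_i(\chi)\ge\pi(K'\times\{b\})\inf_{x\in K'}B_x(b).$$

So $\chi(b)=O(p_i(\chi))$, and convexity gives the bound on $K$.

Let $d\ge2$, and take $\pi$ from (N). For a.e. $x$,

$$\epsilon(x):=\min_{y\in K,\,|e|=1}\int1\wedge\big(e\cdot(y'-y)\big)^+\,\pi_x(dy')>0.$$

For $y\in K$, the convex function $B_x\ge0$ is at least $B_x(y)$ on the part of $I$ in some half-space with $y$ on its boundary. Hence

$$\pi_x(\chi)-\chi(x)\ge\epsilon(x)\sup_KB_x\ge\epsilon(x)\inf_a\sup_K|\chi-a|.$$

Integrating in $x$ proves (5).

By (5), convexity and a diagonal argument, a subsequence of $(\chi_i^m)$ converges pointwise to a normalized spread $\chi_i$, for every $i$. For $x\in I$ we have $\chi_i^m(y)\ge\chi_i^m(x)-C_x|y-x|$ on $J$, uniformly in $m$. Two applications of Fatou's lemma therefore show that $p_i$ is lower semicontinuous under this convergence.

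By Komlós' theorem, we may pass to forward convex combinations such that each $g_i^m$ converges $\mu_i$-a.e. to a finite limit. Let $g_i$ be the limit where it exists, and $\infty$ elsewhere. Convexity of $p$ and Fatou's lemma give $p(S)\le c$. Forward convex combinations do not decrease $\liminf W^m$, so the limit operation yields the required hedge. ∎

## 4. Simple hedges near compact sets

### A duality for countably many dates

Let $\Theta$ be a countable totally ordered set with a largest element $*$. Let $E=(\mathbb R^d\times K_0)^\Theta$, where $K_0$ is a compact metric space, and write $x_\alpha$ for the $\mathbb R^d$-coordinates. Let $\xi_0,\dots,\xi_n$ be finite linear combinations of the $x_\alpha$, with $\xi_n=x_*$.

Let $\mathcal N$ be the set of laws on $E$ under which $x$ is a martingale in the canonical filtration $(\mathcal G_\alpha)$ and $\xi_i\sim\mu_i$. Assume $\mathcal N\ne\emptyset$. Consider finite sums

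$$\Psi=\sum_i\psi_i(\xi_i)+\sum_lh_l\cdot(x_*-x_{\alpha_l}),$$

with cost $\sum_i\mu_i(\psi_i)$. Here $\psi_i$ is continuous with linear growth, and $h_l$ is a bounded continuous function of finitely many coordinates of index at most $\alpha_l$.

**Lemma 5.** *Let $f_N:E\to[-\infty,\infty)$ be upper semicontinuous, bounded above, and decreasing to $f$. If $c>\sup_{Q\in\mathcal N}Q(f)$, then $\Psi>f_N$ for some $N$ and some $\Psi$ of cost less than $c$.*

*Proof.* Each $x_\alpha$ is dominated in convex order by $\mu_n$, so $\mathcal N$ is weakly compact. Hence $\sup_QQ(\cdot)$ is continuous along decreasing sequences of upper semicontinuous functions bounded above. Each such function is a decreasing limit of bounded continuous functions of finitely many coordinates. We may therefore assume that $f_N=f$ is of the latter kind.

Let $\mathcal V$ be the space of continuous functions of finitely many coordinates with linear growth. For $g\in\mathcal V$, let $j(g)$ be the infimum of the costs of all $\Psi\ge g$. The function

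$$\beta_R(x)=\sqrt{1+((|x|-R)^+)^2}-1$$

is convex and $C^1$ with bounded gradient, and

$$\beta_R(x_\alpha)\le\beta_R(x_*)-\nabla\beta_R(x_\alpha)\cdot(x_*-x_\alpha).$$

Thus $j(\beta_R(x_\alpha))\le\mu_n(\beta_R)\to0$ as $R\to\infty$. Also $j(g)\ge Q(g)$ for $Q\in\mathcal N$. So $j$ is finite and sublinear on $\mathcal V$.

By Hahn–Banach there is a linear $L\le j$ with $L(f)=j(f)$. It is positive, and $L(\Psi)$ equals the cost of $\Psi$. If $g\in\mathcal V$ is cut off where one of its coordinates exceeds $2R+2$, the error is at most $C_g\sum_\alpha\beta_R(x_\alpha)$, a finite sum. The theorems of Riesz and Kolmogorov therefore represent $L$ by a probability $Q$ on $E$. The identity for $L(\Psi)$ says that $Q\in\mathcal N$. Hence $j(f)=Q(f)<c$. Adding a small constant makes the inequality strict. ∎

### Returning to continuous time

Fix a countable dense set $\mathbb T\subset[0,T]$ containing all $t_i$. Give $\mathbf C$ the uniform topology and $\mathbf D$ the topology of pointwise convergence on $\mathbb T$. In both cases $\Omega$ is a Borel subset of a Polish space, with Borel $\sigma$-field $\mathcal F_T$.

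We use the following *interpolation*. Given a martingale $M_1,\dots,M_k$ with mean $x$ and times $s<s_1<\dots<s_k$, there is a continuous martingale that starts from $x$ at time $s$ and has this joint law at $s_1,\dots,s_k$. To construct it, generate the $M_l$ successively from Brownian increments and take conditional expectations of $M_k$. The construction is measurable in the data and preserves boundedness. With Strassen's theorem it also shows that $\mathcal M\ne\emptyset$.

**Proposition 6.** *Let $z\mapsto(\omega(z),r(z))$ be a continuous map from a metric space to $\Omega\times[0,\infty)$, with $r(z)\le F(\omega(z))$. Let $K$ be compact and $c>v(F)$. There is a normalized simple hedge with $p(S)<c$ such that $W_T(\omega(z))\ge r(z)$ for all $z$ in a neighbourhood of $K$ with $\omega(z)\in\Omega^*$.*

*Proof.* Put

$$F_0(\omega)=\max\big(\{0\}\cup\{r(z):z\in K,\ \omega(z)=\omega\}\big).$$

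Then $F_0\le F$, $F_0$ is bounded, and $\{F_0\ge a\}$ is compact for $a>0$. Steps 1 and 2 construct

$$\Phi=\sum_i\psi_i(X_{t_i})+(H\cdot X)_T>F_0\quad\text{on }\Omega,\qquad\sum_i\mu_i(\psi_i)<c. \tag{6}$$

Here $H$ is bounded and simple, the $\psi_i$ are continuous with linear growth, and $\Phi$ is continuous near $\omega(K)$. It follows that $\Phi(\omega(z))>r(z)$ near $K$. Step 3 turns $\Phi$ into a simple hedge.

**Step 1: $\Omega=\mathbf D$.** Take $\Theta=\mathbb T$, $K_0=[0,1]^q$ and $\xi_i=x_{t_i}$. Write $w_t=(x_t,a_t)$ for the coordinates and regard $\Omega$ as a subset of $E$. Extend $F_0$ by zero. Let $f=F_0$ on the closed set where $a$ is nondecreasing, and $f=-\infty$ elsewhere. By Lemma 5, it suffices to prove $Q(F_0)\le v(F)$ for every $Q\in\mathcal N$ under which $a$ is nondecreasing.

The right limits $w_t^+$ along $\mathbb T$ exist a.s. and form a càdlàg path, with $x_t^+=E[x_T\mid\mathcal G_{t+}]$. This path may have the wrong marginals, so we repair it. For $i<n$ let $B_i=\{w_{t_i}^+\ne w_{t_i}\}$. On $[t_i,t_{i+1})$ define

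$$\tilde w_t=w_{t_i}\ \text{ on }B_i,\qquad\tilde w_t=w_t^+\ \text{ off }B_i,$$

and put $\tilde w_T=w_T$. Then $\tilde w\in\mathbf D$ and $\tilde w_{t_i}=w_{t_i}$. Also $\tilde w=w$ whenever $w\in\Omega$.

To check the martingale property, let $t\in[t_i,t_{i+1})$ and let $Y$ be a bounded function of $\tilde w|_{[0,t]}$. Since $Y1_{B_i^c}$ is $\mathcal G_{t+}$-measurable, $E[Y1_{B_i^c}(x_T-x_t^+)]=0$. On $B_i$, the variable $Y$ equals a $\mathcal G_{t_i}$-measurable $Y'$, and

$$E[Y'1_{B_i}(x_T-x_{t_i})]=E[Y'1_{B_i}(x_{t_i}^+-x_{t_i})]=E[Y'(x_{t_i}^+-x_{t_i})]=0.$$

Thus the law $P$ of $\tilde w$ belongs to $\mathcal M$, and $Q(F_0)\le E_P[F]$.

**Step 2: $\Omega=\mathbf C$.** Choose $\ell_k>0$ such that every path in $\omega(K)$ oscillates by less than $1/k$ on intervals of length $\ell_k$. Let $\tau_N$ be the first time at which such an oscillation reaches $1/k$ for some $k\le N$, or $T$ if there is none. It is a stopping time, and $\tau_N=T$ near $\omega(K)$.

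Let $\Theta$ be $\mathbb T$ followed by $n$ further indices. Write the coordinates as $(x_t,a_t,\gamma_t)_{t\in\mathbb T}$ and $y_1,\dots,y_n$, where $\gamma_t\in[0,T]$. The compact coordinates at the last $n$ indices are not used. Put $y_0=x_T$ and $\xi_j=x_{t_j}+y_j-x_T$. A stopping time $\tau$ defines a map $\iota_\tau:\Omega\to E$ by

$$(x_t,a_t,\gamma_t)=(X_{t\wedge\tau},A_{t\wedge\tau},t\wedge\tau),\qquad y_j=X_{t_j\vee\tau}.$$

Then $\xi_j\circ\iota_\tau=X_{t_j}$, and every $\Psi\circ\iota_\tau$ has the form of the sum in (6).

The map $\iota_{\tau_N}$ takes values in the closed set $E_N$ defined by these conditions:

- $\gamma_t=t\wedge\gamma_T$, and $a$ is nondecreasing;
- $|(x_t,a_t)-(x_s,a_s)|\le1/k$ whenever $k\le N$ and $|\gamma_t-\gamma_s|<\ell_k$;
- $y_j=x_T$ whenever $t_j<\gamma_T$.

Transport $F_0$ to $E$ by the continuous injection $\iota_T$, and extend it by zero. Let $f_N$ be this function on $E_N$ and $-\infty$ elsewhere. If $\Psi>f_N$, then $\Phi=\Psi\circ\iota_{\tau_N}$ satisfies (6). By Lemma 5, it remains to prove $Q(F_0)\le v(F)$ for $Q\in\mathcal N$ carried by $\bigcap_NE_N$.

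Under such a $Q$, the pair $(x,a)$ extends to a continuous path that is constant after $\tau=\gamma_T$. Put

$$\tilde x_t=x_t+y_j-x_T\quad(t_j\le t<t_{j+1}),\qquad\tilde x_T=y_n.$$

Let $t\in[t_j,t_{j+1})$. On $\{\tau>t\}\in\mathcal G_{t+}$, the path $\tilde x$ equals $x$ up to time $t$. On $\{\tau\le t\}$ we have $\tilde x_t=y_j$, and both this event and the past are known at the index of $y_j$. Hence $\tilde x$ is a martingale in the filtration $(\mathcal H_t)$ of $(\tilde x,a)$. It has the required marginals and can jump only at $t_1,\dots,t_n$. Setting $F_0=0$ on discontinuous paths, we have $E[F_0(\tilde x,a)]\ge Q(F_0)$.

We remove the jumps in increasing order of $j$ by announcing them slightly in advance. Let $B=\{\Delta\tilde x_{t_j}\ne0\}$ and $b=Q(B\mid\mathcal H_{t_j-})$. Take an independent uniform variable $U'$, and set

$$U=bU'\ \text{ on }B,\qquad U=b+(1-b)U'\ \text{ off }B.$$

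Then $U$ is uniform and independent of $\mathcal H_{t_j-}$, and $B=\{U<b\}$ a.s.

The process $\tilde x$ remains a martingale for $\mathcal H_t'=\mathcal H_t\vee\sigma(U)$. Before $t_j$ this follows from the independence of $U$, and after $t_j$ from that of $U'$. The jump at $t_j$ vanishes off $B$ and has mean zero given $\mathcal H_{t_j-}$. It therefore also has mean zero given $\mathcal H_{t_j-}\vee\sigma(B,U')$.

Take $s_l\uparrow t_j$ in $(t_{j-1},t_j)$. Let $\sigma$ be the first $s_l$ with $l\ge l_0$ and $Q(B\mid\mathcal H_{s_l}')>1/2$. These conditional probabilities converge to $1_B$. So $\sigma<t_j$ on $B$, and $Q(\sigma<t_j,B^c)\le\varepsilon$ for large $l_0$.

On $\{\sigma<t_j\}$, freeze $a$ at time $\sigma$ and continue $\tilde x$ by interpolating the conditional law of $(\tilde x_{t_j},\dots,\tilde x_{t_n})$ given $\mathcal H_\sigma'$. This preserves the marginals and the martingale property, and removes the jump at $t_j$. It alters a continuous path with probability at most $\varepsilon$.

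After $n$ such steps we obtain $P\in\mathcal M$ with $E_P[F_0]\ge Q(F_0)-n\varepsilon\sup F_0$. Let $\varepsilon\to0$.

**Step 3: admissibility.** As in [BNT, NST], we use convex envelopes. For $1\le i\le n$ let

$$\chi_i(x)=\inf E\Big[\sum_{j\ge i}\psi_j(M_j)\Big],$$

where the infimum runs over martingales $(M_i,\dots,M_n)$ with mean $x$ that take finitely many values.

Fix a path up to a time $t\in[t_{i-1},t_i)$. Freeze $A$, and continue $X$ by interpolating such a martingale with mean $X_t$. The future trading gains have mean zero. Taking expectations in $\Phi\ge0$ gives

$$\sum_{j<i}\psi_j(X_{t_j})+\chi_i(X_t)+(H\cdot X)_t\ge0. \tag{7}$$

In particular $\chi_i$ is finite. It is convex, by mixing martingales, and it has linear growth.

Put $g_i=\psi_i+\chi_{i+1}-\chi_i$. For $i\ge1$, the choice $M_i=x$ shows that $g_i\ge0$. For $i=0$, use (7) at $t=0$. The resulting portfolio $S$ has price $\sum_i\mu_i(\psi_i)$. The left side of (7) is $S_t+(H\cdot X)_t$, and $S_T+(H\cdot X)_T=\Phi$. So we have a simple hedge, which we normalize. ∎

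## 5. The optimal pathwise hedge

For any $f:\Omega\to[0,\infty]$, let $\Pi(f)$ be the infimum of the prices of normalized pathwise hedges with $W_T\ge f$ on $\Omega^*$. By Lemma 4, the infimum is attained when finite, and $f_m\uparrow f$ implies $\Pi(f_m)\uparrow\Pi(f)$.

We prove $\Pi(F)\le v(F)$ by Choquet's argument. Suppose that $\Pi(F)>c>v(F)$. The set $\{(\omega,r):0\le r<F(\omega)\}$ is analytic and nonempty. It is therefore the image of a continuous map $z\mapsto(\omega(z),r(z))$ on $\mathbb N^{\mathbb N}$. For $B\subset\mathbb N^{\mathbb N}$ put

$$F_B(\omega)=\sup\big(\{0\}\cup\{r(z):z\in B,\ \omega(z)=\omega\}\big).$$

By continuity from below, we can choose $b_1,b_2,\dots$ successively so that

$$\Pi(F_{B_k})>c,\qquad B_k=\{z:z_1\le b_1,\dots,z_k\le b_k\}.$$

The set $K=\bigcap_kB_k$ is compact, and each of its neighbourhoods contains some $B_k$. Proposition 6 then gives $\Pi(F_{B_k})<c$ for large $k$, a contradiction.

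Thus, if $v(F)<\infty$, there is a pathwise hedge with

$$p(S)\le v(F),\qquad W_T\ge F\ \text{ on }\Omega^*. \tag{8}$$

## 6. From pathwise hedges to stochastic integrals

**Theorem 7.** *Let $(S,W)$ be a pathwise hedge. For every $P\in\mathcal M$ there is an $(S,P)$-admissible $H$ with $S_T+(H\cdot X)_T\ge W_T$, $P$-a.s. It can be chosen independently of $P$ as described in Theorem 1(c).*

This completes the proof of Theorem 1. Indeed, (8) and Theorem 7 give (a)–(c). Theorem 7 also shows that (a) implies (b), and Lemma 3 shows that (b) implies $p(S)\ge v(F)$.

We prove Theorem 7 by finding properties that hold for simple hedges and survive convex combinations and limits. Pointwise convergent convex functions on $J$ are uniformly bounded on compact subsets of $J$. In the limit operation we therefore have, a.s. under each $P\in\mathcal M$,

$$D:=\sup_{m,t}|S_t^m|<\infty,\qquad G=\liminf_mG^m,\qquad G^m\ge-S^m. \tag{9}$$

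We also use the fact that a predictable process with a.s. bounded paths is locally bounded [DM, VIII.11]. Localizing sequences are taken to equal $T$ eventually, a.s.

### 6.1 Continuous paths

Here $S$ and $G$ are predictable, and $G_0=0$. Fix $P$, and let $Q\sim P$ be any local martingale measure for $X$. We claim:

> For each stopping time $\tau$ such that the stopped process $G^\tau$ is bounded below, $G^\tau$ is a $Q$-supermartingale.

For a simple hedge, $G$ is a continuous local martingale, so the claim holds. For a limit, (9) gives a localizing sequence $(\tau_a)$ with $G^m\ge-a$ on $[0,\tau_a]$ for all $m$. By Fatou's lemma, $G^{\tau\wedge\tau_a}$ is a supermartingale. A second application lets $a\to\infty$. Convex combinations are localized in the same way. This proves the claim.

Now take a localizing sequence $(\tau_a)$ with $S\le a$ on $(0,\tau_a]$. Put

$$\bar G_t=\limsup_{\mathbb T\ni s\downarrow t}G_s\quad(t<T),\qquad\bar G_T=G_T.$$

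Let $Y^a$ be the same regularization of $G^{\tau_a}$. It is a càdlàg supermartingale under every $Q$ as above, with $Y_0^a\le0$. The optional decomposition theorem [FK] says that such a process has the form

$$Y^a=Y_0^a+H^a\cdot X-C^a,$$

with $C^a$ nondecreasing and $C_0^a=0$. We have $Y^a=\bar G$ on $[0,\tau_a)$, and on all of $[0,T]$ when $\tau_a=T$. Hence $\bar G$ is a semimartingale, and $d[\bar G,X]=d[X]\,H^a$ on $[0,\tau_a]$.

We identify the integrand from this covariation, as in [NN, N2]. The process $\bar G$ does not depend on $P$. On the Borel set where it is finite and càdlàg, Karandikar's construction [Ka] gives nonanticipative versions of $[\bar G,X]$ and $[X]$ that are valid under every $P$. Their left derivatives with respect to $\operatorname{tr}[X]$ give predictable densities $b$ and $c$, also independent of $P$.

Put $H=c^+b$, where $c^+$ is the pseudoinverse. Then $c(H-H^a)=0$ $\mathfrak m_P$-a.e. on $[0,\tau_a]$. Thus $H$ is integrable and $H\cdot X=H^a\cdot X$ there. It follows that $H\cdot X\ge\bar G$ on $[0,T]$. Since $S$ is right-continuous, $\bar G\ge-S$. This proves Theorem 7 for $\mathbf C$.

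### 6.2 Càdlàg paths

Fix $P$. In this subsection "a.e." refers to $\mathfrak m_P$. For $t\in(t_{i-1},t_i]$ put

$$L_t(y)=S_{t_{i-1}}+\chi_i(y)-\chi_i(X_{t_{i-1}}).$$

We say that an integrand $H$, with $\Gamma=H\cdot X$, *represents* $(S,W)$ if the following hold.

- **(R1)** Almost surely, $\Gamma\ge G$ on $[0,T]$.
- **(R2)** Almost everywhere, $\Gamma_{t-}+H_t\cdot(y-X_{t-})+L_t(y)\ge0$ for all $y\in J_i(X_{t_{i-1}})$.

Condition (R1) gives admissibility and the inequality in Theorem 7. Condition (R2) says that the portfolio would survive a jump to $y$.

A simple hedge is represented by its own strategy. For $t<t_i$, condition (R2) is the inequality $W_t\ge0$ on the path that jumps to $y$ at time $t$ and then stays constant. It extends to $t=t_i$ because the affine function $y\mapsto\Gamma_{t-}+H_t\cdot(y-X_{t-})$ does not change between trading times. Representation is clearly preserved by convex combinations.

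For a mean $\Lambda$ and a sequence $a=(a^m)$ in $\mathbb R^d$, put

$$\Lambda^*(a)=\lim_k\Lambda(a1_{\{|a|\le k\}})$$

if the limit exists, and $\Lambda^*(a)=0$ otherwise. Suppose that $\theta^1\le\theta^2\le\cdots$ are sequences of zeros and ones such that each $a\theta^k$ is bounded. Then

$$\Lambda(\theta^k)\to1\ \text{ and }\ \sup_k\Lambda(|a|\theta^k)<\infty\quad\Longrightarrow\quad\Lambda^*(a)=\lim_k\Lambda(a\theta^k). \tag{10}$$

To see this, regard $\Lambda$ as a probability on the Stone–Čech compactification of $\mathbb N$. The continuous extension of $a$, with values in $\mathbb R^d\cup\{\infty\}$, is integrable by monotone convergence. Both sides equal its integral.

**Lemma 8.** *In the limit operation, suppose that $H^m$ represents $(S^m,W^m)$ for every $m$. There is a mean $\Lambda$ such that $H=\Lambda^*((H^m)_m)$ represents $(S,W)$. Any medial limit is such a mean.*

Lemma 8 proves Theorem 7 for each fixed $P$. For a fixed medial limit, the formula for $H$ does not involve $P$ and preserves universal measurability. The same induction then gives one integrand for all $P$.

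*Proof of Lemma 8.* Let $\bar p=\sup_mp(S^m)$, $\Gamma^m=H^m\cdot X$ and $V^m=S^m+\Gamma^m\ge0$. We work with predictable versions of the $H^m$.

**Step 1: bounds.** Write $[s,s']$ for a period and $O$ for the union of its components. Exhaust $O$ by compact sets $K_j\subset\operatorname{int}K_{j+1}$, and put

$$\rho_j=s'\wedge\inf\{t\ge s:X_t\notin K_j\}.$$

Then $X_-\in K_j$ on $(s,\rho_j]$. If $\rho_j<s'$ for all $j$, then either $X$ is constant during the period, or $X$ or $X_-$ reaches an endpoint at time $\lim_j\rho_j$. By absorption,

$$(s,s']\setminus\bigcup_j(s,\rho_j]\quad\text{is }\mathfrak m_P\text{-null}. \tag{11}$$

When $X_{t-}\in O$, condition (R2) reads

$$V_{t-}^m+H_t^m\cdot(y-X_{t-})+\chi_i^m(y)-\chi_i^m(X_{t-})\ge0.$$

Letting $y$ range over a small ball about $X_{t-}$ gives

$$|H_t^m|\le\kappa_t(1+V_{t-}^m). \tag{12}$$

Here $\kappa\ge1$ is predictable, independent of $m$, and bounded on each $(s,\rho_j]$. We set $H^m=0$ on a predictable null set so that (12) holds everywhere.

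Let $\sigma^{m,k}=\inf\{t:V_t^m>k\}$ and $\theta^{m,k}=1_{(0,\sigma^{m,k}]}$. By Lemma 3 and (12),

$$P(\sigma^{m,k}\le T)\le\bar p/k,\qquad|H^m|\theta^{m,k}\le(1+k)\kappa.$$

**Step 2: averaging.** Consider the countably many sequences, indexed by $m$,

$$\theta^{m,k},\qquad H^m\theta^{m,k}/\kappa,\qquad|H^m|\theta^{m,k}/\kappa\qquad(k\in\mathbb N).$$

After scaling, they form one bounded sequence $(f^m)$ in $L^2(\mathfrak m_P;\ell^2)$. Write $\langle a^m\rangle_r=\sum_{m\ge r}\lambda_m^ra^m$ for finite convex combinations with deterministic weights.

We can arrange that $\langle f^m\rangle_r\to\Lambda((f^m)_m)$ a.e. If $\Lambda$ is a medial limit, it commutes with scalar products in $L^2$. By Hahn–Banach, $\Lambda((f^m)_m)$ then lies in the closed convex hull of every tail, which provides the weights. In general, weak compactness and Mazur's lemma provide weights for which $\langle f^m\rangle_r$ converges a.e. We then define $\Lambda(a)$ as the limit of $\langle a^m\rangle_r$ along a free ultrafilter.

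Put $V_r^*=\sup_t\langle V_t^m\rangle_r$. Lemma 3, applied to the averaged portfolio, gives $P(V_r^*>a)\le\bar p/a$. Hence $\liminf_rV_r^*<\infty$ a.s. along any subsequence. Almost everywhere,

$$\Lambda\big((|H^m|\theta^{m,k})_m\big)\le\kappa\big(1+\liminf_rV_r^*\big),\qquad1-\Lambda\big((\theta^{m,k})_m\big)\le\liminf_r\langle1_{\{\sigma^{m,k}\le T\}}\rangle_r.$$

The last random variable has mean at most $\bar p/k$. So (10) yields

$$H=\lim_k\lim_r\langle H^m\theta^{m,k}\rangle_r\quad\text{a.e.}$$

By a diagonal choice, we may pass to a subsequence and find $k_r\to\infty$ such that

$$\hat H^r:=\langle H^m\theta^{m,k_r}\rangle_r\to H\ \text{ a.e.},\qquad\varepsilon_r:=\langle1_{\{\sigma^{m,k_r}\le T\}}\rangle_r\to0\ \text{ a.s.}$$

From now on we use the version of $H$ that equals $\lim_r\hat H^r$ where this limit exists and zero elsewhere.

The integral $\hat\Gamma^r=\hat H^r\cdot X$ is the average of the processes $\Gamma^m$ stopped at $\sigma^{m,k_r}$. Since $\Gamma^m\ge-D$,

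$$\hat\Gamma_t^r+D\ge(1-\varepsilon_r)\inf_{m\ge r}(\Gamma_t^m+D).$$

Consequently, along this or any further subsequence,

$$Z:=\liminf_r\hat\Gamma^r\ge\liminf_m\Gamma^m\ge G. \tag{13}$$

Let $D_t=\sup_m\sup_{u<t}|S_u^m|$. Average (R2) over the indices that have not been stopped before $t$, and use the lower bound $-D_t$ for the others. Almost everywhere and for all $y\in J_i(X_{t_{i-1}})$,

$$\hat\Gamma_{t-}^r+\hat H_t^r\cdot(y-X_{t-})\ge-\langle\theta_t^{m,k_r}L_t^m(y)\rangle_r-\varepsilon_rD_t. \tag{14}$$

The right side tends to $-L_t(y)$.

**Step 3: inside the components.** On $(s,\rho_j]$, inequality (12) gives

$$|\hat H^r|\le C_j(1+V_r^*),\qquad|H|\le C_j\big(1+\liminf_rV_r^*\big).$$

Thus $H$ is integrable there. Project all these integrands onto a ball of large radius. The truncated integrals converge uniformly in probability, by bounded convergence. By the local character of stochastic integration, truncation changes the integrals only on events whose probabilities are small uniformly in $r$. After passing to a subsequence,

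$$\int_s^{\cdot}\hat H^r\,dX\to\int_s^{\cdot}H\,dX\quad\text{uniformly on }[s,\rho_j],\text{ a.s.},$$

for every $j$ and every period. We define $Z$ along this subsequence.

We now prove, by induction over the periods, that $H$ is integrable and $Z\le\Gamma:=H\cdot X$. Assume this up to time $s$. The convergence just proved gives

$$Z\le\Gamma\ \text{ on }[0,\rho_j],\qquad\liminf_r\hat\Gamma_{t-}^r\le\Gamma_{t-}\ \text{ on }(s,\rho_j]. \tag{15}$$

Together with (11) and (14), this proves (R2) in the period. If $d\ge2$, then $\rho_j=s'$ eventually, and the induction step is complete.

**Step 4: endpoints, $d=1$.** It remains to handle paths that reach an endpoint, near which $H$ can be unbounded.

*Integrability.* Take $\delta$ and $N$ from the proof of Lemma 3, and put

$$M^j=\big((H+\delta)1_{(0,\rho_j]}\big)\cdot X.$$

By (13) and (15), $\Gamma\ge-S$ on $[0,\rho_j]$. So (4) gives $M^j\ge-N^{\rho_j}$. Hence $M^j$ is a local martingale and a supermartingale, and $E|M_\tau^j|\le2p(S)$ for every stopping time $\tau\le T$.

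Let $\tau_a$ be the first time at which some $|M^j|$ exceeds $a$. Then

$$P(\tau_a\le T)\le2p(S)/a,\qquad E\sup_{t\le\tau_a\wedge T}|M_t^j|\le a+2p(S).$$

Davis' inequality, monotone convergence and (11) give

$$E\Big[\Big(\int_0^{\tau_a\wedge s'}(H+\delta)^2\,d[X]\Big)^{1/2}\Big]<\infty.$$

So $H$ is integrable up to $s'$, and $\Gamma_{\rho_j}\to\Gamma_{s'}$.

*No gain appears at the endpoint.* By (11), at times of the period beyond all the $\rho_j$ we have $Z=Z_{s'}$ and $\Gamma=\Gamma_{s'}$. It therefore suffices to prove $Z_{s'}\le\Gamma_{s'}$ on $\{X_s\in I\}\cap\bigcap_j\{\rho_j<s'\}$, for each component $I$.

Take a compact interval $K\subset J$ containing $J\setminus I$. Take a compact interval $K'\subset J$ that is a neighbourhood of $K$ relative to $J$. Work on $\{X_s\in K\cap I\}$, and let

$$\rho=s'\wedge\inf\{t\ge s:X_t\notin K\}.$$

There is a finite $\mathcal F_s$-measurable $C$, independent of $r$, such that for $s<t\le\rho$ we have $\hat\Gamma_{t-}^r\ge-C$, and the right side of (14) is at least $-C$ on $K'$.

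Fix $a>0$, and suppose that $\hat\Gamma_{t-}^r\le a$ for such a $t$. Almost surely, (14) holds at all jump times, and its left side at $y=X_t$ is $\hat\Gamma_t^r$. That side is affine in $y$, at most $a$ at $X_{t-}\in K$, and at least $-C$ on $K'$. If $X_t\notin K'$, then $t=\rho$, and the endpoint of $K'$ that is crossed has positive distance from $K$. Affine extrapolation gives, in all cases,

$$\hat\Gamma_t^r\ge-\Xi,\qquad\Xi=C'(1+|X_\rho|),$$

where $C'$ is $\mathcal F_s$-measurable and independent of $r$. Restricting to events on which $C'$ is bounded, we may assume that $\Xi$ is integrable.

On $\{\rho_j<\rho\}$, run $\hat\Gamma^r$ from $\rho_j$ until $\rho$ or until it exceeds $a$. The stopped integral is bounded below by $-\Xi$, so it is a supermartingale. Hence

$$E\big[(-\Xi)\vee(\hat\Gamma_\rho^r\wedge a)\mid\mathcal F_{\rho_j}\big]\le\hat\Gamma_{\rho_j}^r.$$

Put $Y=(-\Xi)\vee(Z_\rho\wedge a)$. Fatou's lemma and (15) give

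$$E[Y\mid\mathcal F_{\rho_j}]\le\Gamma_{\rho_j}\quad\text{on }\{\rho_j<\rho\}.$$

By (11), $X_\rho$ and $\hat\Gamma_\rho^r$ are the limits of the values at $\rho\wedge\rho_j$. So $Y$ is measurable for $\bigvee_j\mathcal F_{\rho_j}$. Martingale convergence gives $Y\le\Gamma_{s'}$ on $\bigcap_j\{\rho_j<\rho\}$.

Let $a\to\infty$ and $K\uparrow J$. On $\Omega^*$ we have $\rho=s'$ for large $K$, so $Z_{s'}\le\Gamma_{s'}$. This completes the induction, and (13) gives (R1). ∎

## 7. Some assumption is needed in higher dimension

The following example uses an irrational rotation, a device familiar from Ambrosio and Pratelli [AP].

**Proposition 9.** *There are compactly supported laws $\mu_0,\mu_1$ on $\mathbb R^5$ in convex order and a bounded Borel $f\ge0$ with the following properties. Every martingale coupling maximizes $\pi(f)$. No Borel functions $\varphi_0,\varphi_1$, finite a.e. for $\mu_0$ and $\mu_1$ respectively, satisfy*

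$$\varphi_0(x)+\pi_x(\varphi_1)=\pi_x(f(x,\cdot))\quad\mu_0\text{-a.e.} \tag{16}$$

*for every martingale coupling $\pi$.*

An optimal hedge would replicate $f(X_0,X_T)$ under every optimal model. Taking conditional means in the models that jump only at $T$ would give (16). So no measurable dual optimizer exists on $\mathbf D$, or in the one-step problem.

*Proof.* Let $z$ be uniform on $\mathbb R/\mathbb Z$, and let $\alpha$ be irrational. Put

$$\gamma(z)=(e^{2\pi iz},e^{4\pi iz})\in\mathbb R^4,\qquad y_z^\pm=(\gamma(z),\pm1),\qquad x_z=\big(\tfrac12(\gamma(z)+\gamma(z+\alpha)),0\big).$$

Let $\mu_0$ be the law of $x_z$. Let $\mu_1$ be the law of $y_z^\pm$ with an independent fair sign.

The function

$$w\mapsto\big(1-\cos2\pi(w-z)\big)\big(1-\cos2\pi(w-z-\alpha)\big)$$

is affine in $\gamma(w)$, nonnegative, and zero only at $z$ and $z+\alpha$. Hence $z\mapsto x_z$ is injective, and a martingale kernel at $x_z$ charges only $y_z^\pm$ and $y_{z+\alpha}^\pm$. The barycentre condition forces it to equal $b(z)\kappa_z^++(1-b(z))\kappa_z^-$ for some $b(z)\in[0,1]$, where

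$$\kappa_z^\pm=\tfrac12\big(\delta_{y_z^\pm}+\delta_{y_{z+\alpha}^\mp}\big).$$

The second marginal is $\mu_1$ exactly when $b(z)=b(z-\alpha)$ a.e. By ergodicity, the couplings correspond to the constants $b\in[0,1]$.

Let $f(x_z,y)=1_{[0,1/2)}(z)$ for $y\in\{y_z^+,y_{z+\alpha}^-\}$, and let $f=1/2$ elsewhere. Every coupling has value $1/2$.

Suppose that (16) holds, and put $u(z)=\frac12(\varphi_1(y_z^+)-\varphi_1(y_z^-))$. Subtracting the cases $b=1$ and $b=0$ gives

$$u(z)-u(z+\alpha)=\pm\tfrac12\quad\text{a.e.}$$

Thus $e^{2\pi iu}$ is a measurable eigenfunction of the rotation with eigenvalue $-1$. This is impossible, because the eigenvalues are the numbers $e^{2\pi ik\alpha}$ with $k\in\mathbb Z$. ∎
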